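\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{THA}{Theorem A}
\newtheorem*{THB}{Theorem B}
\newtheorem*{THC}{Theorem C}
\newtheorem*{THD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
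\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Counting linear spaces in hypersurfaces of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the largest finite number of $k$-planes on a smooth complex hypersurface of degree $d$ in $\bP^n$ grows like $d^{n-k}$, for all $k\geq1$ and $n\geq 2k+1$. More generally, we bound the degree of the part of each dimension of the Fano variety of an arbitrary projective algebraic set. In the case of lines, smooth hypersurfaces attain the exponent in every dimension up to $n-3$. The exponent $n-k$ also bounds the number of families of $k$-dimensional subvarieties of any fixed degree. As a further application, we find the optimal exponents for the degree of the anomalous locus of a subvariety of a torus.
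\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subseteq\bP^n$ be a closed subset of the complex projective space, defined by forms of degree at most $d$. For $1\leq k\leq n-1$, the $k$-planes contained in $X$ are the points of the Fano variety
$$F_k(X):=\{\Lambda\in\bG(k,n)\ |\ \Lambda\subseteq X\},$$
which we always take with its reduced structure. We write $F_k(X)_t$ for the union of its irreducible components of dimension $t$, and we compute degrees in the Pl\"ucker embedding. Thus $\deg F_k(X)_0$ is the number of isolated $k$-planes of $X$.

A smooth hypersurface of degree $d\geq2$ can contain a $k$-plane only if $n\geq2k+1$. In this range, we set
$$\nu_{k,n}(d):=\max\{\#F_k(X)\ |\ X\subset\bP^n\mbox{ smooth hypersurface of degree }d,\ F_k(X)\mbox{ finite}\}.$$
The study of these numbers goes back to the $27$ lines on a cubic surface. Salmon's flecnodal surface gives $\nu_{1,3}(d)\leq d(11d-24)$. This was improved to $(d-2)(11d-6)$ by Segre \cite{Seg43} and to $11d^2-30d+18$ by Bauer and Rams \cite{BR}, while the Fermat surface has $3d^2$ lines. The case of planes on fourfolds is much more recent. Patel, Riedl, Smith and Tseng \cite{PRST} obtained a bound of order $d^4$, and Beheshti and Mukhopadhyay \cite{BM} proved
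$$\nu_{2,5}(d)\leq225d^3-1370d^2+1800d\qquad\mbox{for }d\geq6,$$
which has the same order as the $15d^3$ planes of the Fermat fourfold.

To our knowledge, these are the only two pairs $(k,n)$ for which the order of growth of $\nu_{k,n}(d)$ has been determined. In general, B\'ezout's theorem on the Grassmannian gives the exponent $(k+1)(n-k)$. We show that the correct exponent is $n-k$. The upper bound needs no hypothesis on $X$, and it covers the components of every dimension:

\begin{THA}
There is a constant $C$, depending only on $n$, such that for every closed subset $X\subseteq\bP^n$ defined by forms of degree at most $d$, and for all $k$ and $t$,
$$\deg F_k(X)_t\ \leq\ C\,d^{\,n-k-\lceil t/(k+1)\rceil}.$$
In particular, $X$ has at most $Cd^{n-k}$ isolated $k$-planes.
\end{THA}

The planes counted here need not be reduced points of the Fano scheme, and $X$ may contain families of $k$-planes besides them. Characteristic zero is essential (see Remark \ref{REM:charp}). The constant $C$ is effective but very large: we determine exponents, and we do not improve the explicit constants quoted above for $(k,n)=(1,3)$ and $(2,5)$.

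In the opposite direction we construct smooth examples:

\begin{THB}
Let $k\geq1$ and $d\geq(k+1)(n-k)$. Let $t=(k+1)b+\varepsilon$, with $b\geq0$ and $\varepsilon\in\{0,1\}$, and assume $n\geq2(k+b)+1+\varepsilon$. Then there is a smooth hypersurface $X\subset\bP^n$ of degree $d$ with
$$\deg F_k(X)_t\ \geq\ (d-n)^{\,n-k-\lceil t/(k+1)\rceil}.$$
If $t=0$, one can choose $X$ with $F_k(X)$ finite.
\end{THB}

For all $n\geq2k+1$ and $d\geq(k+1)(n-k)$, Theorems A and B give
$$(d-n)^{n-k}\ \leq\ \nu_{k,n}(d)\ \leq\ C\,d^{n-k}.$$
For instance, the largest finite number of lines on a smooth threefold in $\bP^4$ has order $d^3$. When $k=1$, the hypotheses of Theorem B allow every $t\leq n-3$. For each such $t$, the largest value of $\deg F_1(X)_t$ among smooth hypersurfaces therefore has order $d^{n-1-\lceil t/2\rceil}$.

One can ask the same question for conics, or for subvarieties of any given degree $e$. The exponent given by B\'ezout's theorem then tends to infinity with $e$. However, Guth and Zahl \cite{GZ} extended the flecnode polynomial to curves of bounded degree on surfaces in three-space, keeping its degree linear in $d$. We prove that the exponent is independent of $e$ in all dimensions. Let $\cC_{k,e}(X)$ be the variety parametrizing the irreducible subvarieties of $X$ of dimension $k$ and degree $e$. For an irreducible component $Z$ of it, let $S_Z\subseteq X$ be the closure of the union of the members of $Z$.

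\begin{THC}
There is a constant $C$, depending only on $n$ and $e$, such that for every closed subset $X\subseteq\bP^n$ defined by forms of degree at most $d$, and for all $k$,
$$\sum_Z d^{\,\dim S_Z}\deg S_Z\ \leq\ C\,d^n,$$
where $Z$ runs over the irreducible components of $\cC_{k,e}(X)$. In particular, there are at most $Cd^{n-k}$ such components.
\end{THC}

Our method also applies to foliations whose leaves are not algebraic. For a subvariety $X$ of the torus $\bG_m^n$, Bombieri, Masser and Zannier \cite{BMZ} studied the union $X^{a}$ of the anomalous subvarieties of $X$ (see Definition \ref{DEF:anomalous}) and proved that it is closed. We bound its degree:

\begin{THD}
There is a constant $C$, depending only on $n$, with the following property. If $X\subsetneq\bG_m^n$ is irreducible and defined by polynomials of degree at most $d$, then the $j$-dimensional components of $X^a$ have total degree at most $Cd^{n-j}$. The exponent is optimal for $1\leq j\leq n-2$.
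\end{THD}

All the upper bounds come from one inequality, Theorem \ref{THM:main}, for the subvarieties along which a system of $1$-forms has a large kernel. The classical approach imposes higher and higher contact between a line and $X$. Its difficulty is that a contact locus can be very far from reduced, so that the number of derivatives needed to cut it down grows with $d$. We instead replace each ideal by the multiplier ideal at its log canonical threshold, which is locally radical and is generated in controlled degree. The process then ends after a bounded number of steps. Different subvarieties have different thresholds, so the process has many branches, and we control all of them together by a linear independence argument.

Several ideas in this proof come from earlier work. The alternation of radicals and Jacobian minors is that of Kohn's algorithm \cite{Kohn}. Vanishing theorems were used to produce equations of small degree in \cite{EV} and \cite{EL}. The final count follows the bound of R\'onyai, Babai and Ganapathy on zero-patterns \cite{RBG}. The closest earlier result to Theorem \ref{THM:main} is Binyamini's B\'ezout theorem for ordinary differential equations \cite{Bin}, which concerns one-dimensional leaves. It may well give another approach to the case $k=1$, $t=0$ of Theorem A. For leaves of arbitrary dimension, polynomial degree bounds were obtained by Binyamini and Daw \cite{BD}.

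\medskip
Section \ref{SEC:prel} fixes the notation and collects what we need about multiplier ideals. The main inequality is proved in Section \ref{SEC:tangency}, in three steps. We deduce Theorem A in Section \ref{SEC:fano} (Theorem \ref{THM:fano}) and construct the examples of Theorem B in Section \ref{SEC:examples} (Theorem \ref{THM:examples}). Section \ref{SEC:chow} contains Theorem C (Theorem \ref{THM:chow}) and a generalization of the flecnodal surface. Theorem D is the subject of Section \ref{SEC:tori} (Theorem \ref{THM:anomalous} and Proposition \ref{PROP:anomaloussharp}).

\section{Preliminaries and notation}
\label{SEC:prel}

We work over $\bC$, and subvarieties are closed and irreducible. Fix positive integers $n,s,d$, and set
$$P=\bP^n\times\bP^s,\qquad N=n+s.$$
We denote by $\pi_1,\pi_2$ the two projections and by $H,\sigma$ the pullbacks of the two hyperplane classes. We identify $\bA^N=\bA^n\times\bA^s$, with coordinates $(x,u)$, with a standard open subset of $P$. We will use the following objects:
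\begin{itemize}
\item the very ample class $A=dH+\sigma$;
\item the {\bf $A$-degree} $\deg_AW=W\cdot A^{\dim W}$ of a subvariety $W\subseteq P$ (for a subvariety of $\bA^N$, we take that of its closure);
\item for an integer $c\geq1$, the space $R_c=H^0(P,\cO_P(cA))$, regarded as the space of polynomials on $\bA^N$ of degree at most $cd$ in $x$ and at most $c$ in $u$.
\end{itemize}
The spaces $R_c$ increase with $c$, are stable under partial derivatives, and satisfy $R_cR_{c'}\subseteq R_{c+c'}$. Moreover
\begin{equation}
\label{EQ:dimR}
\dim R_c\leq(cd+1)^n(c+1)^s\leq(c+1)^Nd^n.
\end{equation}
The exponent of $d$ in \eqref{EQ:dimR} does not involve $s$. This is why the dimension of the parameter space will not affect our exponents. For a subspace $E\subseteq R_c$, we write $V(E)$ for its zero locus in $\bA^N$.

\begin{lemma}
\label{LEM:degrees}
Let $W\subseteq P$ be a subvariety of dimension $w$, and let $S=\pi_1(W)$. Then:
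\begin{enumerate}[(a)]
\item $\deg_AW\geq d^j\,(W\cdot H^j\sigma^{w-j})$ for $0\leq j\leq w$;
\item $W\cdot H^j\sigma^{w-j}\geq\deg S$ for $j=\dim S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H$ and $\sigma$ are nef, all the terms in the expansion of $W\cdot(dH+\sigma)^w$ are non-negative. This gives (a). The number in (b) is the product of $\deg S$ and the degree in $\bP^s$ of a general fibre of $W\to S$.
\end{proof}

We also recall some standard facts on Chow varieties (see \cite[Section I.3]{Kol}). For $1\leq k\leq n-1$, the effective cycles of dimension $k$ and degree $e$ in $\bP^n$ are parametrized by a closed subset $B$ of some projective space $\bP^s$. If $Y_b$ is the support of the cycle $b$, the incidence correspondence
\begin{equation}
\label{EQ:incidence}
\cU=\{(x,b)\in\bP^n\times B\ |\ x\in Y_b\}\subset P
\end{equation}
is closed. The reduced and irreducible cycles form an open subset $B^\circ\subseteq B$. For a closed $X\subseteq\bP^n$ the condition $Y_b\subseteq X$ is closed in $B$, and we set
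$$\cC_{k,e}(X)=\{b\in B^\circ\ |\ Y_b\subseteq X\}.$$
For $e=1$ we have $B=B^\circ=\bG(k,n)$ in the Pl\"ucker embedding, and $\cC_{k,1}(X)=F_k(X)$.

\subsection{Multiplier ideals and thresholds}

We refer to \cite[Chapter 9]{Laz} for this material. Let $0\neq E\subseteq R_c$ be a subspace and let $\fa\subseteq\cO_P$ be its base ideal. Choose a log resolution $\mu:P'\to P$ of $\fa$ and write
$$\fa\cdot\cO_{P'}=\cO_{P'}\Big(-\sum r_iG_i\Big),\qquad K_{P'/P}=\sum k_iG_i.$$
For a rational number $\lambda>0$, the {\bf multiplier ideal} is
$$\cJ(\fa^\lambda)=\mu_*\cO_{P'}\Big(\sum(k_i-\lfloor\lambda r_i\rfloor)G_i\Big).$$
It is trivial outside the zero locus of $\fa$. Its stalk at the generic point of a subvariety $W$ is
\begin{equation}
\label{EQ:stalk}
\{g\in\cO_{P,W}\ |\ \ord_{G_i}g\geq\lfloor\lambda r_i\rfloor-k_i\ \mbox{ whenever }W\subseteq\mu(G_i)\}.
\end{equation}
For a subvariety $W\subseteq V(E)$, the {\bf log canonical threshold} of $E$ along $W$ is
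$$\lambda_E(W)=\min\Big\{\frac{k_i+1}{r_i}\ \Big|\ r_i>0,\ W\subseteq\mu(G_i)\Big\}.$$
For fixed $E$ it takes finitely many values. It equals the threshold at a general point of $W$, so it is at most the threshold $N$ of a maximal ideal. By \eqref{EQ:stalk},
\begin{equation}
\label{EQ:vanishes}
\cJ(\fa^\lambda)\mbox{ vanishes on }W\quad\iff\quad\lambda\geq\lambda_E(W).
\end{equation}

\begin{theorem}[Nadel vanishing, {\cite[Corollary 9.4.15]{Laz}}]
\label{THM:nadel}
Let $\fa$ be a nonzero ideal sheaf on a smooth projective variety $P$, and let $\lambda>0$ be rational. Let $D$ and $L$ be divisors such that $\fa\otimes\cO_P(D)$ is globally generated and $L-\lambda D$ is big and nef. Then
$$H^i(P,\cO_P(K_P+L)\otimes\cJ(\fa^\lambda))=0\qquad\mbox{for }i>0.$$
\end{theorem}

In our case $-K_P$ is ample. Taking $D=cA$ and $L=mA-K_P$, we get
\begin{equation}
\label{EQ:nadel}
H^i(P,\cJ(\fa^\lambda)(mA))=0\qquad\mbox{for }i>0,\quad 0<\lambda\leq N,\quad m\geq Nc.
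\end{equation}
For a rational number $0<\lambda\leq N$ we define
$$E[\lambda]:=H^0(P,\cJ(\fa^\lambda)(2NcA))\subseteq R_{2Nc}.$$
We also set $E[\lambda^-]:=E[\lambda-\eta]$ for a sufficiently small rational $\eta>0$; this space does not depend on $\eta$.

\begin{lemma}
\label{LEM:multiplier}
Let $0\neq E\subseteq R_c$, let $0<\lambda\leq N$ be rational, and let $W\subseteq V(E)$ be a subvariety. Then:
\begin{enumerate}[(a)]
\item $V(E[\lambda])\subseteq V(E)$;
\item if $\lambda=\lambda_E(W)$, then $E[\lambda]$ generates a proper radical ideal of $\cO_{P,W}$;
\item $E[\lambda^-]$ vanishes on $W$ if and only if $\lambda_E(W)<\lambda$;
\item the isolated points of $V(E)$ impose independent conditions on $R_{Nc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2Nc-i\geq Nc$ for $i\leq N$. Hence, by \eqref{EQ:nadel}, the sheaf $\cJ(\fa^\lambda)(2NcA)$ is $0$-regular with respect to $A$. By Mumford's theorem \cite[Theorem 1.8.5]{Laz} it is globally generated, so $E[\lambda]$ generates $\cJ(\fa^\lambda)$ on $\bA^N$. This gives (a), and (c) follows from \eqref{EQ:vanishes}.

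If $\lambda=\lambda_E(W)$, all the integers $\lfloor\lambda r_i\rfloor-k_i$ occurring in \eqref{EQ:stalk} are at most $1$, and at least one of them equals $1$. The stalk is therefore a non-empty intersection of prime ideals, namely those of the corresponding centres $\mu(G_i)$. This proves (b).

For (d), let $\Sigma\subset P$ be the subscheme defined by $\cJ(\fa^N)$. By \eqref{EQ:vanishes}, its support in $\bA^N$ is $V(E)$. Each isolated point of $V(E)$ is thus the support of a connected component of $\Sigma$. By \eqref{EQ:nadel}, the restriction $R_{Nc}\to H^0(\cO_\Sigma(NcA))$ is surjective, and so the values at these points can be prescribed arbitrarily.
\end{proof}

\section{Tangency loci of systems of differential forms}
\label{SEC:tangency}

In this section we prove the inequality on which all our upper bounds rest. Fix an integer $1\leq r\leq N$ and a finite collection $\omega=(\omega_1,\dots,\omega_l)$ of polynomial $1$-forms on $\bA^N$. We denote by $\ker\omega(p)\subseteq T_p\bA^N$ their common kernel at the point $p$. No integrability condition is imposed.

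\begin{definition}
A subvariety $W\subseteq\bA^N$ is {\it $r$-tangent} to $\omega$ if
$$\dim(T_pW\cap\ker\omega(p))\geq r\qquad\mbox{for general }p\in W.$$
For a closed subset $M\subseteq\bA^N$, we denote by $\cW(M)$ the set of $r$-tangent subvarieties of $M$ which are maximal for inclusion.
\end{definition}

\begin{theorem}
\label{THM:main}
Assume that the coefficients of the forms $\omega_i$ belong to $R_c$, and that $M=V(E_0)$ for a nonzero subspace $E_0\subseteq R_c$. Then $\cW(M)$ is finite and
$$\sum_{W\in\cW(M)}\deg_AW\ \leq\ N(m+1)^N\,d^n,\qquad\mbox{where }m=2N(2N^2)^Nc.$$
\end{theorem}

In Step 1 we describe an operation on systems of equations which lowers the dimension of the zero locus near a given $W\in\cW(M)$. In Step 2 we iterate this operation and record the thresholds which occur. In Step 3 we use them to construct many independent elements of $R_m$.

\subsection{Step 1}

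For a subvariety $W$ of a closed set $M'$, let $\dim_WM'$ be the largest dimension of an irreducible component of $M'$ containing $W$.

Let $0\neq E\subseteq R_{c'}$, with $c'\geq c$, and let $0<\lambda\leq N$ be rational. Consider the matrices whose rows are the coefficient vectors of forms chosen among
$$\omega_1,\dots,\omega_l\qquad\mbox{and}\qquad dg,\ \ g\in E[\lambda].$$
We denote by $E^\lambda$ the vector space spanned by $E[\lambda]$ and by all the minors of order $N-r+1$ of these matrices. The entries lie in $R_{2Nc'}$ and the minors have order at most $N$, so
\begin{equation}
\label{EQ:growth}
0\neq E^\lambda\subseteq R_{2N^2c'}.
\end{equation}
By construction, a point $p\in V(E[\lambda])$ belongs to $V(E^\lambda)$ if and only if the space
$$K_p:=\ker\omega(p)\cap\bigcap_{g\in E[\lambda]}\ker dg(p)$$
has dimension at least $r$.

\begin{lemma}
\label{LEM:drop}
Let $W\in\cW(M)$. Assume that $W\subseteq V(E)\subseteq M$, and set $\lambda=\lambda_E(W)$. Then
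$$W\subseteq V(E^\lambda)\subseteq V(E).$$
Moreover, if $\dim_WV(E)>\dim W$, then $\dim_WV(E^\lambda)<\dim_WV(E)$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:multiplier}(a), we have $V(E^\lambda)\subseteq V(E[\lambda])\subseteq V(E)$. By part (b) of the same lemma, $E[\lambda]$ vanishes on $W$. For general $p\in W$, the space $K_p$ then contains $T_pW\cap\ker\omega(p)$, which has dimension at least $r$. Hence $W\subseteq V(E^\lambda)$.

Suppose now that the local dimension does not drop. Then $V(E^\lambda)$ has a component $W'\supseteq W$ with $\dim W'=\dim_WV(E)$. For dimension reasons, $W'$ is also a component of $V(E[\lambda])$.

The ideal generated by $E[\lambda]$ is radical in $\cO_{P,W}$, and hence in the localization $\cO_{P,W'}$. It is therefore the maximal ideal of $\cO_{P,W'}$. It follows that, at a general point $p\in W'$, the differentials $dg(p)$ cut out exactly $T_pW'$, that is
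$$K_p=T_pW'\cap\ker\omega(p).$$
As $p\in V(E^\lambda)$, this space has dimension at least $r$. Thus $W'$ is an $r$-tangent subvariety of $M$ containing $W$. By maximality $W'=W$, and so $\dim_WV(E)=\dim W$.
\end{proof}

\subsection{Step 2}

Let $W\in\cW(M)$. Starting from $E_0(W)=E_0$, we define for $i=1,\dots,N$
$$\lambda_i=\lambda_{E_{i-1}(W)}(W),\qquad E_i(W)=E_{i-1}(W)^{\lambda_i}.$$
This is well defined, since Lemma \ref{LEM:drop} gives $W\subseteq V(E_i(W))\subseteq M$ at every step. By \eqref{EQ:growth},
$$E_i(W)\subseteq R_{c_i},\qquad\mbox{where }c_i=(2N^2)^ic.$$
We call $\tau(W)=(\lambda_1,\dots,\lambda_N)$ the {\bf type} of $W$, and we order types lexicographically.

The space $E_i(W)$ depends on $W$ only through the numbers $\lambda_1,\dots,\lambda_i$. We may therefore write $E_i(\tau)$ for it, where $\tau=\tau(W)$.

\begin{lemma}
\label{LEM:types}
Let $W_1,\dots,W_q\in\cW(M)$ have the same type $\tau$. Then:
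\begin{enumerate}[(a)]
\item each $W_j$ is an irreducible component of $V(E_N(\tau))$;
\item there is a polynomial $g_\tau\in R_{Nc_N}$ which is not identically zero on any $W_j$, and which vanishes on every $W'\in\cW(M)$ with $\tau(W')<\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\dim_{W_j}V(E_i(\tau))$ are smaller than $N$ and do not increase with $i$. By Lemma \ref{LEM:drop}, they decrease strictly until they reach $\dim W_j$. This proves (a).

Write $\tau=(\lambda_1,\dots,\lambda_N)$. For each $i$, choose a general element
$$g_i\in E_{i-1}(\tau)[\lambda_i^-]\subseteq R_{c_N},$$
and set $g_\tau=g_1\cdots g_N$. The threshold of $E_{i-1}(\tau)$ along $W_j$ is exactly $\lambda_i$. By Lemma \ref{LEM:multiplier}(c), the polynomial $g_i$ does not vanish identically on $W_j$. Since $W_j$ is irreducible, neither does $g_\tau$.

Let now $W'$ have type $(\lambda_1',\dots,\lambda_N')<\tau$, and let $i$ be the first index at which the two types differ. Then $E_{i-1}(W')=E_{i-1}(\tau)$, and the threshold of this space along $W'$ is $\lambda_i'<\lambda_i$. By Lemma \ref{LEM:multiplier}(c) again, $g_i$ vanishes on $W'$.
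\end{proof}

\subsection{Step 3}

Fix an integer $w$, and let $\cW'$ be any finite set of $w$-dimensional members of $\cW(M)$. For each type $\tau$ occurring in $\cW'$, let $g_\tau$ be given by Lemma \ref{LEM:types}, applied to the members of $\cW'$ of that type.

Choose general $a_1,\dots,a_w\in R_1$, and for $W\in\cW'$ set
$$\Gamma_W=W\cap V(a_1,\dots,a_w).$$
Since $A$ is very ample, Bertini's theorem shows that $\Gamma_W$ consists of $\deg_AW$ distinct points, and that it avoids any proper closed subset of $W$ fixed in advance. We may thus assume that $\Gamma_W$ is disjoint from:
\begin{itemize}
\item the other members of $\cW'$;
\item the components of $V(E_N(\tau(W)))$ different from $W$;
\item the zero locus of $g_{\tau(W)}$.
\end{itemize}
Let $\Gamma_\tau$ be the union of the sets $\Gamma_W$ with $\tau(W)=\tau$, and let $\Gamma$ be the union of all the $\Gamma_\tau$. These unions are disjoint.

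\smallskip
\noindent\underline{Claim: $\#\Gamma\leq\dim R_m$}. Every point of $\Gamma_\tau$ is an isolated zero of the subspace
$$E_N(\tau)+\langle a_1,\dots,a_w\rangle\subseteq R_{c_N}.$$
By Lemma \ref{LEM:multiplier}(d), for each $\gamma\in\Gamma_\tau$ there is $h_\gamma\in R_{Nc_N}$ which takes the value $1$ at $\gamma$ and vanishes at the other points of $\Gamma_\tau$. The product
$$f_\gamma=g_\tau h_\gamma\in R_{2Nc_N}=R_m$$
is nonzero at $\gamma$. It vanishes on $\Gamma_\tau\setminus\{\gamma\}$, and on $\Gamma_{\tau'}$ for all $\tau'<\tau$. If we order $\Gamma$ compatibly with the types, the matrix $(f_\gamma(\gamma'))_{\gamma,\gamma'\in\Gamma}$ is triangular with nonzero diagonal. The polynomials $f_\gamma$ are therefore linearly independent, which proves the claim.

\smallskip
By the claim and \eqref{EQ:dimR},
$$\sum_{W\in\cW'}\deg_AW=\#\Gamma\leq(m+1)^Nd^n.$$
The bound does not depend on $\cW'$. Hence $\cW(M)$ has finitely many members of dimension $w$, and the inequality holds for the set of all of them. Summing over $w=0,\dots,N-1$ completes the proof of Theorem \ref{THM:main}.\qed

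\section{The degree of Fano varieties}
\label{SEC:fano}

We now apply Theorem \ref{THM:main} to the incidence correspondence \eqref{EQ:incidence}. We keep the degree $e$ arbitrary at first, since the same statement will be used in Section \ref{SEC:chow}.

Let $Z$ be an irreducible component of $\cC_{k,e}(X)$. The fibres of $\cU$ over $Z$ are irreducible of dimension $k$, so exactly one component of $\cU\cap(\bP^n\times Z)$ dominates $Z$. We denote its closure in $P$ by $W_Z$. It has dimension $\dim Z+k$. The condition $Y_b\subseteq\pi_1(W_Z)$ is closed and holds for general $b\in Z$, so $\pi_1(W_Z)=S_Z$.

\begin{proposition}
\label{PROP:families}
There is a constant $C=C(n,e)$ such that, for every closed subset $X\subseteq\bP^n$ defined by forms of degree at most $d$ and every $1\leq k\leq n-1$,
$$\sum_Z\deg_AW_Z\leq Cd^n,$$
where $Z$ runs over the irreducible components of $\cC_{k,e}(X)$.
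\end{proposition}

\begin{proof}
There is an integer $c$, depending only on $n,k,e$, such that $\cU$ is cut out in $P$ by forms of bidegree $(c,c)$. This property is preserved by linear changes of coordinates on the two factors. We may thus assume that $\bA^N$ meets every $W_Z$. The set
$$M=\cU\cap(X\times\bP^s)\cap\bA^N$$
is the zero locus of a subspace of $R_c$, which is nonzero because $k<n$.

Take $\omega=(du_1,\dots,du_s)$ and $r=k$. By generic smoothness, a subvariety $W\subseteq\bA^N$ is $k$-tangent if and only if the general fibre of $\pi_2|_W$ over its image has dimension at least $k$. In particular $W_Z\cap\bA^N$ is $k$-tangent.

We check that it is maximal. Let $W\supseteq W_Z$ be the closure of a $k$-tangent subvariety of $M$, and set $Z'=\pi_2(W)\cap B^\circ$. This is a dense open subset of $\pi_2(W)$, so it is irreducible, and it contains $Z$. For general $b\in Z'$, the fibre of $W$ over $b$ is a closed subset of $Y_b\cap X$ of dimension at least $k$. As $Y_b$ is irreducible of dimension $k$, we get $Y_b\subseteq X$. Hence $Z'\subseteq\cC_{k,e}(X)$, and so $Z'=Z$. It follows that $\dim W=\dim Z+k$, and $W=W_Z$.

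The subvarieties $W_Z\cap\bA^N$ are thus distinct members of $\cW(M)$, and Theorem \ref{THM:main} gives the inequality. Taking the maximum over the finitely many values of $k$, the constant depends only on $n$ and $e$.
\end{proof}

Assume now $e=1$. We use the Schubert calculus of $\bG(k,n)$, as in \cite[Section 14.7]{Ful}. The Schubert classes $\sigma_\rho$ are indexed by the partitions $\rho$ with at most $k+1$ parts, each at most $n-k$. By Kleiman's transversality theorem, they have non-negative intersection with every subvariety of dimension $|\rho|$. We have $\sigma_1=\sigma$, and the special class $\sigma_a$ is that of the $k$-planes meeting a linear space of codimension $k+a$. Hence, if $Z$ is a component of $F_k(X)$ of dimension $t$ and $0\leq a\leq t$, the projection formula gives
\begin{equation}
\label{EQ:schubert}
Z\cdot\sigma_a\sigma_1^{t-a}=W_Z\cdot H^{k+a}\sigma^{t-a}.
\end{equation}

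\begin{lemma}
\label{LEM:schubert}
Let $Z$ be a component of $F_k(X)$ of dimension $t$, and let $a=\lceil t/(k+1)\rceil$. Then
$$\deg S_Z\ \leq\ \deg Z\ \leq\ (k+1)^t\,d^{-k-a}\deg_AW_Z.$$
\end{lemma}

\begin{proof}
By Pieri's formula, $\sigma_1^t$ is a combination of the classes $\sigma_\rho$ with $|\rho|=t$. Each coefficient counts the ways of building $\rho$ one box at a time, so it is at most $(k+1)^t$. Since $\rho$ has at most $k+1$ parts, its first part is at least $a$. Hence $\rho$ can be built starting from the partition $(a)$, and $\sigma_\rho$ occurs in $\sigma_a\sigma_1^{t-a}$. This gives
$$\deg Z=Z\cdot\sigma_1^t\leq(k+1)^t\,Z\cdot\sigma_a\sigma_1^{t-a}.$$
The second inequality now follows from \eqref{EQ:schubert} and Lemma \ref{LEM:degrees}(a).

For the first one, write $\dim S_Z=k+a'$. Since $\sigma_{a'}$ occurs in $\sigma_1^{a'}$, we have $\deg Z\geq Z\cdot\sigma_{a'}\sigma_1^{t-a'}$. By \eqref{EQ:schubert} and Lemma \ref{LEM:degrees}(b), this is at least $\deg S_Z$.
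\end{proof}

We can now prove Theorem A.

\begin{theorem}
\label{THM:fano}
There is a constant $C=C(n)$ such that
$$\deg F_k(X)_t\leq Cd^{\,n-k-\lceil t/(k+1)\rceil}$$
for every closed subset $X\subseteq\bP^n$ defined by forms of degree at most $d$, and for all $k$ and $t$.
\end{theorem}

\begin{proof}
Sum the second inequality of Lemma \ref{LEM:schubert} over the components of dimension $t$, and apply Proposition \ref{PROP:families}. The factor $(k+1)^t$ is bounded in terms of $n$, since $t\leq(k+1)(n-k)$.
\end{proof}

\begin{remark}
\label{REM:charp}
The theorem fails in characteristic $p>0$. If $q$ is a power of $p$, the Fermat hypersurface of degree $d=q+1$ in $\bP^{2k+1}$ contains $\prod_{i=0}^k(q^{2i+1}+1)$ planes of dimension $k$ (see \cite{Seg65}). This number has order $d^{(k+1)^2}$, which is the order given by B\'ezout's theorem on the Grassmannian.
\end{remark}

\section{Smooth hypersurfaces with many linear spaces}
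\label{SEC:examples}

Here we prove Theorem B. Our examples generalize the classical surfaces $\phi(x_0,x_1)=\psi(x_2,x_3)$, which contain the $d^2$ lines joining a root of $\phi$ to a root of $\psi$.

Let $k,b,\varepsilon,t,d$ be as in Theorem B, and set
$$m=k+b,\qquad q=n-2m-\varepsilon\geq1.$$
Then $m+q=n-k-\lceil t/(k+1)\rceil$, and $d\geq(k+1)(n-k)\geq n$. Choose a decomposition
$$\bC^{n+1}=U_0\oplus U_1\oplus\dots\oplus U_m,\qquad\dim U_0=q+1+\varepsilon,\quad\dim U_i=2\ \mbox{ for }i\geq1.$$
Consider the linear system of forms of degree $d$
\begin{equation}
\label{EQ:system}
\cL=\bigoplus_{j=0}^{q-1}\big(\Sym^{d-j}U_0^*\otimes\Sym^jU_1^*\big)\ \oplus\ \bigoplus_{i=1}^m\Sym^dU_i^*.
\end{equation}

\begin{theorem}
\label{THM:examples}
For general $f\in\cL$, the hypersurface $X=V(f)\subset\bP^n$ is smooth and
$$\deg F_k(X)_t\ \geq\ d^m\prod_{j=0}^{q-1}(d-j)\ \geq\ (d-n)^{m+q}.$$
If $t=0$, then $F_k(X)$ is finite and the first inequality is an equality.
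\end{theorem}

\begin{proof}
The system $\cL$ contains $\Sym^dU_i^*$ for every $i=0,\dots,m$. It has therefore no base points, and $X$ is smooth by Bertini's theorem.

Let $Q=\bP(U_0)\times\dots\times\bP(U_m)$, which has dimension $m+q+\varepsilon$. For $z=(z_0,\dots,z_m)\in Q$, let $\Pi_z$ be the $m$-plane spanned by the points $z_i$. Denote by $\cM$ the set of the $m+q$ distinct multidegrees appearing in \eqref{EQ:system}, and write $f=\sum_{\alpha\in\cM}f_\alpha$. In the coordinates $y_0,\dots,y_m$ on $\Pi_z$ given by representatives of the $z_i$, we have
\begin{equation}
\label{EQ:restriction}
f|_{\Pi_z}=\sum_{\alpha\in\cM}f_\alpha(z)\,y^\alpha.
\end{equation}
Thus $\Pi_z\subseteq X$ if and only if $z$ lies in the common zero locus $D\subseteq Q$ of the $f_\alpha$.

The $f_\alpha$ are general sections of globally generated line bundles on $Q$, so they meet transversally. Let $H_i$ be the hyperplane class of the $i$-th factor of $Q$. Since $H_1^2=0$, we get
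\begin{equation}
\label{EQ:degD}
D\cdot H_0^\varepsilon=H_0^\varepsilon\prod_{i=1}^m(dH_i)\prod_{j=0}^{q-1}\big((d-j)H_0+jH_1\big)=d^m\prod_{j=0}^{q-1}(d-j).
\end{equation}
In particular $D$ is non-empty, and it is smooth of pure dimension $\varepsilon$.

\smallskip
\noindent\underline{Claim: every $k$-plane of $X$ lies in $\Pi_z$ for some $z\in Q$}. Suppose that the vector space underlying a $k$-plane $\Lambda$ has a projection of rank at least $2$ to some $U_i$. Then the restriction of $\Sym^dU_i^*$ to $\Lambda$ has dimension at least $d+1$. Containing $\Lambda$ thus imposes at least $d+1$ linear conditions on $\cL$. Since $d+1>\dim\bG(k,n)$, a general $f$ vanishes on no such $\Lambda$. All the projections of a $k$-plane of $X$ therefore have rank at most $1$, which is the claim.

\smallskip
If $t=0$, then $m=k$ and $\varepsilon=0$. By the claim, the $k$-planes of $X$ are exactly the $\Pi_z$ with $z\in D$, and \eqref{EQ:degD} concludes the proof in this case.

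In general, for an irreducible component $D'$ of $D$, let $Z(D')$ be the set of $k$-planes contained in $\Pi_z$ for some $z\in D'$. It is the image of a Grassmann bundle over $D'$, so it is closed and irreducible. A general $k$-plane of $\Pi_z$ has nonzero projection to each $U_i$, and hence determines $z$. It follows that the varieties $Z(D')$ are distinct, and that their dimension is $\varepsilon+(k+1)(m-k)=t$.

\smallskip
\noindent\underline{Claim: each $Z(D')$ is a component of $F_k(X)$}. Let $\Omega\subseteq\bG(k,n)$ be the open set of the planes $\Lambda$ for which the restriction $\cL\to H^0(\cO_\Lambda(d))$ has rank at least $m+q$. By \eqref{EQ:restriction}, a plane $\Lambda\subseteq\Pi_z$ belongs to $\Omega$ if and only if the monomials $y^\alpha$, $\alpha\in\cM$, are linearly independent on $\Lambda$. In that case $f|_\Lambda=0$ forces $z\in D$. Together with the previous claim, this shows that $F_k(X)\cap\Omega$ is contained in the union of the $Z(D')$.

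As these varieties all have the same dimension, it remains to see that each of them meets $\Omega$. For $z\in D'$, consider the line in $\Pi_z$ defined by
$$y_i=y_0+\theta_iy_1\qquad(2\leq i\leq m),$$
where the $\theta_i$ are distinct and nonzero. On this line the monomials become
$$y_0^{d-j}y_1^j\quad(0\leq j<q),\qquad y_1^d,\qquad(y_0+\theta_iy_1)^d\quad(2\leq i\leq m).$$
In a linear relation among them, look at the coefficients of $y_0^{d-j}y_1^j$ for $q\leq j\leq q+m-2$, noting that $q+m-2<d$. They form an invertible Vandermonde system for the coefficients of the last $m-1$ forms. These coefficients vanish, and then so do the others. Every $k$-plane of $\Pi_z$ through this line thus belongs to $\Omega$, and the claim follows.

\smallskip
Finally we compute the variety swept out by $Z(D')$. If $\varepsilon=0$, it is an $m$-plane. If $\varepsilon=1$, the points $z_1,\dots,z_m$ are constant along $D'$, because they are roots of fixed binary forms. In this case $D'$ is a curve in $\bP(U_0)$, and $S_{Z(D')}$ is the cone over it with vertex $\langle z_1,\dots,z_m\rangle$. In both cases $\deg S_{Z(D')}=D'\cdot H_0^\varepsilon$. By the first inequality of Lemma \ref{LEM:schubert},
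$$\deg F_k(X)_t\geq\sum_{D'}\deg S_{Z(D')}=D\cdot H_0^\varepsilon,$$
and we conclude by \eqref{EQ:degD}.
\end{proof}

\begin{remark}
For $n=4$, $k=1$ and $t=0$, the equation is
$$f=g(x_0,x_1,x_2)+x_3\,g'(x_0,x_1,x_2)+x_4\,g''(x_0,x_1,x_2)+\phi(x_3,x_4),$$
with $g,g',g'',\phi$ general of degrees $d,d-1,d-1,d$. For $d\geq6$ it defines a smooth threefold with exactly $d^2(d-1)$ lines.
\end{remark}

\section{Subvarieties of fixed degree}
\label{SEC:chow}

We return to an arbitrary degree $e$ and prove Theorem C.

\begin{theorem}
\label{THM:chow}
With the notation and the constant of Proposition \ref{PROP:families}, we have
$$\sum_Zd^{\,\dim S_Z}\deg S_Z\leq Cd^n.$$
In particular, $\cC_{k,e}(X)$ has at most $Cd^{n-k}$ irreducible components.
\end{theorem}

\begin{proof}
Lemma \ref{LEM:degrees} gives $d^{\dim S_Z}\deg S_Z\leq\deg_AW_Z$, so the inequality follows from Proposition \ref{PROP:families}. Each term of the sum is at least $d^k$, which gives the last statement.
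\end{proof}

Salmon's theorem says that the lines of a non-ruled surface of degree $d$ lie on a second surface, of degree $11d-24$. Apart from the value of the constant, this extends to all dimensions and to subvarieties of any fixed degree. For $n=3$, compare \cite{GZ}.

\begin{corollary}
There is an integer $\beta=\beta(n,e)$ with the following property. Let $X\subset\bP^n$ be an irreducible hypersurface of degree $d$, and assume that the union of its subvarieties of dimension $k$ and degree $e$ is not dense in $X$. Then all these subvarieties lie on a hypersurface of degree $\beta d$ which does not contain $X$.
\end{corollary}

\begin{proof}
By assumption $\dim S_Z\leq n-2$ for every component $Z$ of $\cC_{k,e}(X)$. By \cite{Cha}, a projective variety $S$ of dimension $j$ imposes at most $\binom{m+j}{j}\deg S$ conditions on forms of degree $m$. For $m=\beta d$, this number is at most $(\beta+1)^jd^j\deg S$. By Theorem \ref{THM:chow}, the union of the $S_Z$ therefore imposes at most $C(\beta+1)^{n-2}d^n$ conditions.

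On the other hand, the forms of degree $\beta d$ modulo the equation of $X$ form a space of dimension
$$\sum_{i=0}^{d-1}\binom{\beta d-i+n-1}{n-1}\geq\frac{(\beta-1)^{n-1}}{(n-1)!}\,d^n.$$
This exceeds the number of conditions as soon as $\beta$ is large in terms of $n$ and $C$.
\end{proof}

\section{An application: anomalous loci in tori}
\label{SEC:tori}

In this last section $X\subsetneq\bG_m^n$ is a subvariety, and degrees are those of the closures in $\bP^n$. By a coset we mean a translate of a subtorus.

\begin{definition}[\cite{BMZ}]
\label{DEF:anomalous}
A subvariety $Y\subseteq X$ of positive dimension is {\it anomalous} if it lies in a coset $K$ with
$$\dim Y>\dim X+\dim K-n.$$
We denote by $X^a$ the union of the anomalous subvarieties of $X$.
\end{definition}

By \cite[Theorem 1.4]{BMZ}, the set $X^a$ is closed. Subtori do not vary in an algebraic family, but their Lie algebras belong to one. As usual in this subject, the passage from arbitrary Lie subalgebras back to subtori is made by the following result.

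\begin{theorem}[Ax, {\cite[Theorem 3]{Ax}}]
\label{THM:ax}
Let $y_1,\dots,y_n$ be the coordinate functions on a connected, locally closed complex submanifold $\Delta\subseteq\bC^n$. Let $\kappa$ be the dimension of their $\bQ$-span modulo constants. Then
$$\trdeg_{\bC}\bC(y_1,\dots,y_n,e^{y_1},\dots,e^{y_n})\geq\kappa+\dim\Delta.$$
\end{theorem}

\begin{theorem}
\label{THM:anomalous}
There is a constant $C=C(n)$ such that, if $X$ is defined in $\bG_m^n$ by polynomials of degree at most $d$, then
$$\sum_Sd^{\,\dim S}\deg S\leq Cd^n,$$
where $S$ runs over the irreducible components of $X^a$.
\end{theorem}

\begin{proof}
Fix $1\leq h\leq n-1$, and set
$$r=\max\{1,\ \dim X+h-n+1\},\qquad s=n(n-h).$$
We regard a point $u\in\bA^s$ as a matrix with $n-h$ rows and $n$ columns. Let $M\subset\bA^n\times\bA^s$ be defined by the equations of $X$. Let $\omega$ consist of all the forms $du_{ij}$, together with the polynomial forms
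$$x_1\cdots x_n\sum_{j=1}^nu_{ij}\frac{dx_j}{x_j},\qquad i=1,\dots,n-h.$$
The hypotheses of Theorem \ref{THM:main} hold with $c=n$. Let $\cW_h$ be the set of the members of $\cW(M)$ which meet the open set
$$O=\{(x,u)\ |\ x\in\bG_m^n,\ u\mbox{ has rank }n-h\}.$$
For $W\in\cW_h$, let $S_W\subseteq X$ be the closure of $\pi_1(W\cap O)$ in $\bG_m^n$. By Theorem \ref{THM:main} and Lemma \ref{LEM:degrees},
$$\sum_{h=1}^{n-1}\ \sum_{W\in\cW_h}d^{\,\dim S_W}\deg S_W\leq C(n)\,d^n.$$
It is therefore enough to prove that $X^a$ is the union of the $S_W$.

\smallskip
\noindent\underline{Claim: every anomalous subvariety lies in some $S_W$}. Let $Y\subseteq K$ be as in Definition \ref{DEF:anomalous}, and set $h=\dim K$. Then $1\leq h\leq n-1$ and $\dim Y\geq r$. There is an integer matrix $u_0$ of rank $n-h$ whose rows are the exponents of monomials constant on $K$. All the forms of $\omega$ restrict to zero on $Y\times\{u_0\}$. The closure of this set is thus $r$-tangent and meets $O$, so it lies in a member of $\cW_h$.

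\smallskip
\noindent\underline{Claim: every $S_W$ lies in $X^a$}. Let $(x_0,u_0)$ be a general point of $W\in\cW_h$, and choose a branch $y=\log x$ near $x_0$. Near $(x_0,u_0)$, the holomorphic map
$$(x,u)\longmapsto(u,\ u\cdot y)$$
has constant rank on $W$. The kernel of its differential at a point $p$ is $T_pW\cap\ker\omega(p)$. Hence its fibre through $(x_0,u_0)$ is locally of the form $\exp(\Delta)\times\{u_0\}$, where $\Delta$ is a connected manifold of dimension at least $r$. The manifold $\Delta$ lies in a translate of $\ker u_0$, which has dimension $h$. In particular, the functions $y_j$ generate a field of transcendence degree at most $h$ on $\Delta$.

Let $Y\subseteq X$ be the Zariski closure of $\exp(\Delta)$, and let $\kappa$ be as in Theorem \ref{THM:ax}. Then $Y$ is irreducible, has positive dimension, and lies in a coset of dimension $\kappa$. By Theorem \ref{THM:ax},
$$\dim Y=\trdeg_{\bC}\bC(e^{y_1},\dots,e^{y_n})\geq\kappa+r-h>\dim X+\kappa-n.$$
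Thus $Y$ is anomalous, and $x_0\in X^a$. Such points are dense in $S_W$ and $X^a$ is closed, so $S_W\subseteq X^a$.
\end{proof}

The following examples complete the proof of Theorem D.

\begin{proposition}
\label{PROP:anomaloussharp}
Let $1\leq j\leq n-2$ and $d\geq2n$. There is an irreducible hypersurface $X\subset\bG_m^n$ of degree at most $d$ such that $X^a$ has pure dimension $j$ and degree $(d-n)^{n-j}$.
\end{proposition}

\begin{proof}
Let $g_0,\dots,g_{n-j-1}$ be very general polynomials of degree $d-n$ in $x_1,\dots,x_{n-1}$, and let $X$ be defined by
$$g_0+x_ng_1+\dots+x_n^{n-j-1}g_{n-j-1}=0.$$
This linear system contains $1,x_1,\dots,x_n$, so $X$ is irreducible by Bertini's theorem. Since $X$ is a hypersurface, its anomalous subvarieties are the cosets of positive dimension contained in it. Thus $X^a$ is the union of the one-dimensional cosets of $X$.

Consider a one-dimensional coset on which $x_i$ is not constant, for some $i<n$. The functions $1,x_i,\dots,x_i^{d-n}$ are independent on it, so it imposes at least $d-n+1>n$ conditions on the equation. Such cosets form countably many families of dimension $n-1$, and so a very general $X$ contains none of them. It follows that
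$$X^a=\{g_0=\dots=g_{n-j-1}=0\}\times\bG_m\subset\bG_m^{n-1}\times\bG_m.$$
By the theorems of Bertini and B\'ezout, this set has the stated dimension and degree.
\end{proof}

\end{document}
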